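\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\epsilon}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\GG}{\mathbf{G}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}
\newtheorem{propn}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Words, length and mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many words of given lengths must be multiplied to produce an almost uniform element of an alternating group or of a classical group of large rank. A product of $N\ge2$ disjoint words of lengths $\ell_1,\ldots,\ell_N$ is almost uniform in $L^p$ whenever $\sum 1/\ell_i>1-1/p$, and this condition cannot be weakened. Thus $\ell+1$ words of length $\ell$ suffice in $L^\infty$. For arbitrary finite simple groups we show that $O(\ell)$ words suffice, improving the bound $O(\ell^4)$ of Larsen, Shalev and Tiep. The main tool is a sharp estimate for the probability that a word value lies in a given conjugacy class, which also solves a problem of Liebeck and Shalev.
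\end{abstract}

\subjclass[2020]{Primary 20P05; Secondary 20D06, 20C30, 20C33, 20G40}

\maketitle

\section{Introduction}

Substituting independent uniformly random elements of a finite group $G$ into a word $w\in F_k$ produces a probability distribution $p_{w,G}$ on $G$. Write $P_G(w)=p_{w,G}(1)$, and let $U_G$ be the uniform distribution. For a function $f$ on $G$ put
\[
\|f\|_p=\Big(|G|^{p-1}\sum_{g\in G}|f(g)|^p\Big)^{1/p},\qquad \|f\|_\infty=|G|\max_{g\in G}|f(g)|.
\]
The word $w$ is \emph{almost uniform in $L^p$} on a family of groups if $\|p_{w,G}-U_G\|_p\to0$ as $|G|\to\infty$ in the family. Words are \emph{disjoint} if no variable occurs in two of them.

The probabilistic Waring problem asks how many disjoint non-trivial words must be multiplied to obtain a word that is almost uniform on finite simple groups. For $p=\infty$ this asks for an asymptotic formula for the number of representations of every element. Larsen, Shalev and Tiep \cite{LST} proved that two words suffice for $p=1$. For $p=\infty$ they proved that $2\cdot10^{18}\ell^4$ words of length at most $\ell$ suffice, while $\ell-2$ need not, and they raised the question for general $p$. The bound $O(\ell^4)$ is also the one recorded in the survey \cite{BG}.

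Our first result gives the exact answer for every $p>1$ in large rank. Throughout, $Cl_n(q)$ is a simple classical group over $\F_q$ whose natural module has dimension $n$, and $|w|$ is the length of $w$.

\begin{theorem}\label{waring}
Let $1<p\le\infty$, let $N\ge2$, and let $\ell_1,\ldots,\ell_N\ge2$ be integers. Put $\theta=\sum_i 1/\ell_i$.
\begin{itemize}
\item[(i)] If $\theta>1-1/p$, there exists $n_0$ such that every product $w_1\cdots w_N$ of disjoint non-trivial words with $|w_i|\le\ell_i$ is almost uniform in $L^p$ on the family of all groups $Alt_n$ and $Cl_n(q)$ with $n\ge n_0$.
\item[(ii)] If $\theta\le1-1/p$ and $w=x_1^{\ell_1}\cdots x_N^{\ell_N}$, then $\|p_{w,Alt_n}\|_p\to\infty$ as $n\to\infty$.
\end{itemize}
\end{theorem}

In particular, for $p=\infty$ and words of length at most $\ell$, the number of factors needed in large rank is exactly $\ell+1$. Some condition on the rank is necessary, since $x_1^2x_2^2x_3^2$ is not almost uniform in $L^\infty$ on the groups $PSL_2(q)$ (see \cite[Sec.~1]{LST}). Without any such condition we obtain the correct order of magnitude.

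\begin{theorem}\label{linear}
There is an absolute constant $C$ such that, for every $\ell$, every product of at least $C\ell$ disjoint non-trivial words of length at most $\ell$ is almost uniform in $L^\infty$ on the family of all non-abelian finite simple groups.
\end{theorem}

We have not determined the exact number of factors for this larger family.

Our next result bounds the Fourier coefficients of a single word. Here and below, $\EE$ and $\PP$ refer to a uniformly random substitution in $w$.

\begin{theorem}\label{fourier}
Let $\ell\ge2$ and $\eta>0$. There exists $n_0$ such that if $G=Alt_n$ or $Cl_n(q)$ with $n\ge n_0$, and $w\ne1$ has length at most $\ell$, then
\[
|\EE\,\chi(w)|\le\chi(1)^{1-\frac2\ell+\eta}\qquad\hbox{for all }\chi\in\Irr(G).
\]
\end{theorem}

By Theorem \ref{waring}(ii), the exponent $1-2/\ell$ cannot be lowered. For the word $x^\ell$ on symmetric groups this bound is due to M\"uller and Schlage-Puchta \cite{MSP}.

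All three theorems come from estimates for the fibres of word maps. Larsen and Shalev \cite{LaS2} showed that $p_{w,G}(g)\le|G|^{-\delta(w)}$ for large simple groups $G$, with $\delta(w)>0$. In their work on the girth of random Cayley graphs, Liebeck and Shalev \cite[Thm.~4]{LiS3} proved that $P_G(w)\le|G|^{-1/((2+\e)\ell)}$ for $G=Cl_n(q)$ with $n\ge c(\e)\ell$. They posed the problem of replacing $2+\e$ by $1+\e$, which the word $x^\ell$ shows would be optimal. We solve this problem in the same range of $n$, and for all conjugacy classes at once.

\begin{theorem}\label{prob}
Let $G=Cl_n(q)$, and let $w\ne1$ have length at most $\ell$. Then for every $g\in G$,
\[
\PP(w\in g^G)\le q^{18n}\,|C_G(g)|^{-1/\ell}.
\]
In particular, if $\e>0$ and $n\ge54(1+\frac1\e)\ell$, then $P_G(w)\le|G|^{-\frac{1}{(1+\e)\ell}}$.
\end{theorem}

The proof in \cite{LiS3} follows trajectories of vectors, after Eberhard \cite{Eb}. In the same way Eberhard and Jezernik \cite{EJ} bounded the probability that a word value has a large eigenspace, with an unspecified constant in the exponent. Their bound and the character estimates of \cite{LT} would yield a linear number of factors in large rank, but not the threshold in Theorem \ref{waring}.

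Our argument is different. We multiply one generator by a transvection or reflection and count the ways in which this can be undone, as in the switching method for random graphs \cite{MW}. The count requires certain linear functionals to be independent. We secure this by replacing the word with an extremal element of the group algebra, a step related to the theory of locally linearly dependent operators \cite{BrS}.

The corresponding result for symmetric groups is as follows, where $\cyc$ denotes the number of cycles.

\begin{propn}\label{sym}
Let $w\ne1$ have length at most $\ell$. For all positive integers $n$ and $R$, the value of $w$ in $S_n$ satisfies
\[
\EE\,R^{\cyc(w)}\le\binom{n+R^\ell-1}{n}.
\]
Consequently $P_{S_n}(w)\le4^n\lfloor n^{1/\ell}\rfloor^{-n}=(n!)^{-\frac1\ell+o(1)}$.
\end{propn}

The proof is a short instance of the orbit counting and polymatroid method for word measures developed in \cite{ST}. In \cite[Prop.~5]{LiS3} the exponent $\frac1{2\ell}$ was obtained for positive words. Neither Theorem \ref{prob} nor Proposition \ref{sym} changes the order of magnitude of the girth bounds in \cite{LiS3}.

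We end with two applications. The first concerns algebraic groups.

\begin{corol}\label{rep}
Let $F$ be an algebraically closed field.
\begin{itemize}
\item[(i)] If $\Gamma$ has $k$ generators satisfying a non-trivial relation of length $\ell$, and $n\ge8\ell$, then $\dim\Hom(\Gamma,GL_n(F))\le kn^2-(n-8\ell)^2/\ell$.
\item[(ii)] A product of words as in Theorem \ref{linear} induces a flat morphism on every semisimple algebraic group over $F$.
\end{itemize}
\end{corol}

The second concerns the number $a_n(\Gamma)$ of subgroups of index $n$ in $\Gamma$.

\begin{corol}\label{growth}
If $\Gamma$ has $k$ generators satisfying a non-trivial relation of length $\ell$, then $a_n(\Gamma)\le(n!)^{k-1-\frac1\ell+o(1)}$.
\end{corol}

\section{Proof of Theorem \ref{prob}}

Conjugating $w$ and decreasing $\ell$, we may assume that $w=s_\ell\cdots s_1$ is cyclically reduced, where each $s_c$ is a generator of $F_k$ or its inverse. Extend the sequence $(s_c)$ periodically.

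We first work in the full isometry group. Let $V=\F_Q^n$ with $n\ge4$, where $Q=q^2$ in the unitary case and $Q=q$ otherwise. Let $I$ be $GL(V)$, or the isometry group of a non-degenerate symplectic, hermitian or quadratic form on $V$. For quadratic forms with $n$ odd we take $q$ odd. Put $\nu=2$ if $I=GL(V)$, and $\nu=1$ otherwise.

Fix $g\in I$. Write $V=V_1\oplus V_2\oplus\cdots$ as a sum of cyclic $\F_Q[g]$-modules with minimal polynomials $\mu_1,\mu_2,\ldots$, where $\mu_{j+1}$ divides $\mu_j$. Let $d_j=\deg\mu_j$, so $d_j=0$ for $j>n$. For integers $t\ge0$ put $e_t=\sum_{j>t}d_j$. Then
\begin{equation}\label{kernel}
\dim\ker\mu_{t+1}(g)=t\,d_{t+1}+e_t.
\end{equation}
We also have
\begin{equation}\label{cent}
|C_I(g)|\le Q^{\nu\sum_{t\ge0}e_t}.
\end{equation}
For $I=GL(V)$ this holds because the commuting algebra of $g$ has dimension $\sum(2j-1)d_j$, while $\sum e_t=\sum jd_j$. In the other cases, an element $z\in C_I(g)$ is determined by the images of generators $v_j$ of the modules $V_j$. Once $z$ is known on $W=V_1\oplus\cdots\oplus V_{j-1}$, the vector $zv_j$ is determined modulo $(zW)^\perp$, which has dimension $e_{j-1}$. This gives (\ref{cent}).

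\begin{propn}\label{main}
For uniformly random $\rho\in\Hom(F_k,I)$, the probability that $\rho(w)$ is conjugate to $g$ in $GL(V)$ is at most
\[
Q^{-\frac\nu\ell\sum_{t\ge8\ell}e_t}.
\]
\end{propn}

To prove this we introduce some terminology. Let $\T$ be the set of transvections in $I$, except that in the orthogonal case $\T$ is the set of reflections in non-singular vectors. It is closed under inversion and conjugation, and $\tau-1$ has rank one for each $\tau\in\T$.

Choose $\tau\in\T$ uniformly. In the symplectic, unitary and orthogonal cases, $\im(\tau-1)$ is uniformly distributed on the set of all lines, isotropic lines or non-singular lines respectively, and $\ker(\tau-1)$ is its perpendicular space. These sets contain a proportion at least $Q^{-2}$ of all lines. In the linear case, $(\im(\tau-1),\ker(\tau-1))$ is uniformly distributed on the incident line--hyperplane pairs, which form a proportion at least $Q^{-2}$ of all such pairs. Hence for subspaces $Y,Y'$ of $V$,
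\begin{equation}\label{equi}
\PP(\im(\tau-1)\subseteq Y)\le Q^{2-\codim Y},\qquad \PP(Y'\subseteq\ker(\tau-1))\le Q^{2-\dim Y'}.
\end{equation}
When $I=GL(V)$, the probability that both events hold is at most $Q^{2-\codim Y-\dim Y'}$.

Let $s$ be a generator or its inverse. Call $\rho'$ an \emph{$s$-neighbour} of $\rho$ if $\rho'(s)\rho(s)^{-1}\in\T$ and $\rho,\rho'$ agree on the other generators. This relation is symmetric and is unchanged when $s$ is replaced by $s^{-1}$. Each $\rho$ has $|\T|$ such neighbours. For each of them, $\rank(\rho'(w)-\rho(w))$ is at most the number of occurrences of $s^{\pm1}$ in $w$.

Put $P_0=1$ and $P_c=s_c\cdots s_1$, so that $P_{j\ell}=w^j$. A \emph{$w$-polynomial of degree $b$} is an element $f=\sum_{c=0}^b\alpha_cP_c$ of $\F_Q[F_k]$ with $\alpha_b\ne0$. It is \emph{monic} if $\alpha_b=1$. We extend each $\rho$ linearly to the group algebra.

\begin{lemma}\label{switch}
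Let $E>0$ and $\rho\in\Hom(F_k,I)$. Suppose that some $w$-polynomial $f_0$ satisfies $\dim\ker\rho(f_0)-8\deg f_0\ge E$. Then there is a monic $w$-polynomial $f$, of degree $b\ge1$, such that at least three quarters of the $s_b$-neighbours $\rho'$ of $\rho$ satisfy
\begin{equation}\label{good}
\dim\ker\rho'(f)\ge E+7b\quad\hbox{and}\quad\im\big(\rho'(s_b)-\rho(s_b)\big)\subseteq\im\rho'(f).
\end{equation}
\end{lemma}

\begin{proof}
Choose a monic $f$ maximizing $\dim\ker\rho(f)-8\deg f$. Put $b=\deg f$, $s=s_b$ and $K=\ker\rho(f)$. Then $\dim K\ge E+8b$, and in particular $b\ge1$.

For $h$ in the span of $P_0,\ldots,P_{b-1}$, let $r(h)=\dim\rho(h)K$. Since $\dim\ker\rho(h)\ge\dim K-r(h)$, the choice of $f$ gives
\begin{equation}\label{rk}
r(h)\ge8(b-\deg h)\ge8\qquad\hbox{for }h\ne0.
\end{equation}
If $h\ne h'$ and $r(h),r(h')\le r$, then $r(h-h')\le2r$, so $\deg(h-h')\ge b-r/4$ by (\ref{rk}). Thus an element $h$ with $r(h)\le r$ is determined by its coefficients at the $P_c$ with $b-r/4\le c<b$. There are therefore at most $Q^{r/4}$ such elements.

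Let $\rho'$ be a random $s$-neighbour of $\rho$, say $\rho'(s)=\tau\rho(s)$. Consider the hyperplane
\[
H=\ker(\rho'(s)-\rho(s))=\rho(s)^{-1}\ker(\tau-1).
\]
By (\ref{equi}), the probability that $\rho(h)K\subseteq H$ for some $h\ne0$ is at most
\[
\sum_{r\ge8}Q^{r/4}Q^{2-r}\le\frac{2^{-4}}{1-2^{-3/4}}<\frac14.
\]
Suppose this does not happen, and write $H=\ker\phi$. Then the $b$ functionals $\phi\circ\rho(P_c)$, for $0\le c<b$, are linearly independent on $K$.

Take $v\in K$, put $v_c=\rho(P_c)v$, and suppose that $v_c\in H$ for all $c\le b-2$. We claim that $\rho'(s_c)v_{c-1}=v_c$ for $1\le c\le b-1$. This is clear if $s_c\ne s^{\pm1}$. If $s_c=s$, it holds because $v_{c-1}\in H$. If $s_c=s^{-1}$, then $c\le b-2$, as $P_b$ is reduced. So $v_c\in H$ and $\rho'(s)v_c=\rho(s)v_c=v_{c-1}$, proving the claim. It follows that
\[
\rho'(f)v=\rho'(f)v-\rho(f)v=\big(\rho'(s)-\rho(s)\big)v_{b-1}.
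\]
The vectors $v$ for which also $v_{b-1}\in H$ form a subspace of $\ker\rho'(f)$ of dimension $\dim K-b\ge E+7b$. By the independence of the functionals, we can instead choose $v$ with $v_{b-1}\notin H$. Then $\rho'(f)v$ spans the line $\im(\rho'(s)-\rho(s))$. This proves (\ref{good}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
For real $t\ge0$ put $e(t)=e_{\lfloor t\rfloor}$. Let $\A(t)$ be the set of $\rho$ such that $\rank(\rho(w)-g')\le t$ for some $GL(V)$-conjugate $g'$ of $g$, and let $a(t)=|\A(t)|/|I|^k$. We must bound $a(0)$.

Fix $t$, and suppose that $E:=e(t+8\ell)>0$. Put $u=\lfloor t\rfloor+8\ell$ and $d=d_{u+1}$. The $w$-polynomial $f_0=\mu_{u+1}(w)$ has degree $\ell d$. For matrices $A,B$ and a polynomial $\mu$ of degree $d$ we have $\rank(\mu(A)-\mu(B))\le d\rank(A-B)$. So by (\ref{kernel}), every $\rho\in\A(t)$ satisfies
\[
\dim\ker\rho(f_0)\ge ud+e_u-\lfloor t\rfloor d=8\deg f_0+E.
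\]
Thus Lemma \ref{switch} applies to every $\rho\in\A(t)$.

We now count in the reverse direction. Fix $\rho'$ and a monic $f$ of degree $b$, and write an $s_b$-neighbour $\rho$ of $\rho'$ as $\rho(s_b)=\tau\rho'(s_b)$. Condition (\ref{good}) places $\im(\tau-1)$ in a fixed subspace of codimension at least $E+7b$. By (\ref{equi}), this leaves at most $Q^{2-E-7b}|\T|$ choices for $\rho$. There are $Q^b$ monic $w$-polynomials of degree $b$, and
\begin{equation}\label{sum}
\sum_{b\ge1}Q^b\,Q^{-E-7b}\le Q^{-E-5}.
\end{equation}
All neighbours of elements of $\A(t)$ lie in $\A(t+\ell)$. Counting the pairs $(\rho,\rho')$ supplied by the lemma in two ways, we get $\frac34a(t)\le Q^{-E-3}a(t+\ell)$. Hence
\begin{equation}\label{step1}
a(t)\le Q^{-E}a(t+\ell).
\end{equation}

When $I=GL(V)$ we need more. The contragredient of $g$ has invariant factors of the same degrees $d_j$, and passing to contragredients preserves neighbours and the rank of differences. So the lemma also applies to the action of $\rho\in\A(t)$ on $V^*$. For each $\rho$, fix $w$-polynomials $f,f^*$ of degrees $b,b^*$ given by the lemma for $V,V^*$ respectively. Let $\A_1$ be the set of $\rho\in\A(t)$ with $s_{b^*}=s_b^{\pm1}$, and let $\A_2=\A(t)\setminus\A_1$.

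If $\rho\in\A_1$, at least half of its $s_b$-neighbours satisfy (\ref{good}) both for $f$ on $V$ and for $f^*$ on $V^*$. Fix $\rho',f,f^*$, and write $\rho(s_b)=\tau\rho'(s_b)$ as before. Whether $s_{b^*}$ is $s_b$ or its inverse, the condition on $V^*$ says that $\ker(\tau-1)$ contains a fixed subspace of dimension at least $E+7b^*$. Using the joint form of (\ref{equi}), and applying (\ref{sum}) twice, we obtain
\[
\tfrac12|\A_1|\le Q^{-2E-8}|\A(t+\ell)|.
\]
If $\rho\in\A_2$, then $s_b$ and $s_{b^*}$ involve different generators, and one of these occurs at most $\ell/2$ times in $w$. We use only the neighbours for that generator, which lie in $\A(t+\ell/2)$. Allowing for the two possibilities $V$ and $V^*$, the earlier count gives
\[
\tfrac34|\A_2|\le2Q^{-E-3}|\A(t+\ell/2)|.
\]
Since $2Q^{-8}+\frac83Q^{-3}<1$, we conclude that for $I=GL(V)$,
\begin{equation}\label{step2}
a(t)\le\max\big\{Q^{-2E}a(t+\ell),\;Q^{-E}a(t+\ell/2)\big\}.
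\end{equation}

Finally, put
\[
\Phi(t)=a(t)\,Q^{\frac\nu\ell\int_t^\infty e(x+8\ell)\,dx}.
\]
The function $e$ is non-increasing. So if $e(t+8\ell)>0$, then (\ref{step1}) for $\nu=1$, or (\ref{step2}) for $\nu=2$, shows that $\Phi(t)\le\Phi(t')$ for some $t'\in\{t+\ell/2,\,t+\ell\}$. If $e(t+8\ell)=0$, as happens for all large $t$, then $\Phi(t)=a(t)\le1$. Hence $\Phi(0)\le1$, which is the proposition.
\end{proof}

We can now prove Theorem \ref{prob}. Since $|G|\le q^{n^2}$, we may assume that $n>18$ and $\ell<n$. Discarding unused generators, we may also assume that $k\le\ell$. As $e_t\le n$ and $Q^\nu\le q^2$, Proposition \ref{main} and (\ref{cent}) show that a value of $w$ in $I$ is conjugate to a given $\tilde g\in I$ with probability at most $q^{16n}|C_I(\tilde g)|^{-1/\ell}$.

Write $G=S/Z$, where $S$ is $SL_n(q)$, $SU_n(q)$, $Sp_n(q)$ or $\Omega^{\e}_n(q)$, and $Z$ is its centre. Both $|I:S|$ and $|Z|$ are at most $q^2$. Each preimage $\tilde g\in S$ of $g\in G$ satisfies $|C_G(g)|\le|C_S(\tilde g)|\le|C_I(\tilde g)|$. Conditioning on $\rho(F_k)\le S$ and summing over these preimages gives
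\[
\PP(w\in g^G)\le q^{2+2k+16n}|C_G(g)|^{-1/\ell}\le q^{18n}|C_G(g)|^{-1/\ell}.
\]
For $n>18$ the order formulae give
\begin{equation}\label{order}
q^n\le|G|^{3/n}.
\end{equation}
Hence $P_G(w)\le|G|^{-1/\ell+54/n}$, and the last assertion of the theorem follows.

\section{Proof of Proposition \ref{sym}}

Again we may assume that $w=s_\ell\cdots s_1$ is cyclically reduced. For $\rho\in\Hom(F_k,S_n)$, the number $R^{\cyc(\rho(w))}$ counts the $\rho(w)$-invariant colourings of $\{1,\ldots,n\}$ with $R$ colours. Equivalently, it counts the tuples of colourings $\mathbf c=(c_a)_{a\in\mathbb Z/\ell}$ such that
\begin{equation}\label{col}
c_a\circ\rho(s_a)=c_{a-1}\qquad\hbox{for all }a.
\end{equation}
The group $S_n$ has $\binom{n+R^\ell-1}{n}$ orbits on the set of all tuples $\mathbf c$. So it suffices to show that each orbit $O$ contributes at most $1$ to the expectation.

For $A\subseteq\mathbb Z/\ell$, let $O_A$ be the projection of $O$ to the coordinates in $A$. This is again an $S_n$-orbit. For each of the $2k$ letters $s$, put
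\[
A(s)=\{a-1:s_a=s\}\cup\{a:s_a=s^{-1}\}.
\]
Since $w$ is cyclically reduced, each index $a$ lies in exactly two of these sets, namely $A(s_{a+1})$ and $A(s_a^{-1})$. Shearer's projection inequality \cite{CGFS} therefore gives $|O|^2\le\prod_s|O_{A(s)}|$.

Fix $\mathbf c\in O$ and a generator $x$. The conditions in (\ref{col}) involving $x$ say that $\rho(x)$ carries the tuple $(c_a)_{a\in A(x)}$ to the tuple $(c_a)_{a\in A(x^{-1})}$, taken in a prescribed order. Either this is impossible, or it has probability $|O_{A(x)}|^{-1}=|O_{A(x^{-1})}|^{-1}$. By independence, (\ref{col}) has probability at most $\prod_s|O_{A(s)}|^{-1/2}\le|O|^{-1}$, as required.

For the last assertion, take $R=\lfloor n^{1/\ell}\rfloor$ and note that the identity has $n$ cycles.

\section{Deduction of Theorems \ref{waring} and \ref{fourier}}

In this section $G$ is $Alt_n$ or $Cl_n(q)$. Put $\hat G=S_n$ in the first case and $\hat G=G$ in the second. Let $\zeta_G(s)=\sum_{\chi\in\Irr(G)}\chi(1)^{-s}$. We use the following known results.
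\begin{itemize}
\item[(a)] For each $\e>0$ there is $\delta>0$ such that, for $G=Cl_n(q)$ with $n$ large, $|C_G(g)|\le|G|^\delta$ implies $|\chi(g)|\le\chi(1)^\e$ for all $\chi\in\Irr(G)$ \cite{GLT1,GLT2}.
\item[(b)] For each $\e>0$ and large $n$, if $g\in S_n$ has at most $n^{\e/2}$ cycles, then $|\psi(g)|\le\psi(1)^\e$ for all $\psi\in\Irr(S_n)$ \cite{LaS1}.
\item[(c)] For each $s>0$ there is $n_0$ such that $\zeta_G(s)\to1$ as $|G|\to\infty$ with $n\ge n_0$ \cite{LiS1,LiS2}.
\item[(d)] For $n>18$, the group $Cl_n(q)$ has at most $q^{2n}$ conjugacy classes \cite{FG}.
\end{itemize}
Given $0<\e<1$, define for $g\in G$
\[
M(g)=\max_{\psi\in\Irr(\hat G)}\frac{|\psi(g)|^2}{\psi(1)^{2\e}}\ \ge1.
\]

\begin{lemma}\label{moment}
Let $0<\beta<1/\ell$. If $n$ is large in terms of $\ell,\beta,\e$, then $\EE\,M(w)^\beta\le2$ for every $w\ne1$ of length at most $\ell$.
\end{lemma}

\begin{proof}
First let $G=Cl_n(q)$. By (a), $M(g)=1$ unless $|C_G(g)|>|G|^\delta$. By column orthogonality, $M(g)\le|C_G(g)|$ for all $g$. Theorem \ref{prob}, (d) and (\ref{order}) now give
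\[
\EE\,M(w)^\beta\le1+q^{20n}|G|^{-\delta(1/\ell-\beta)}\le1+|G|^{60/n-\delta(1/\ell-\beta)},
\]
which is at most $2$ for large $n$.

Now let $G=Alt_n$, and put $c=\cyc(g)$. By (b), $M(g)=1$ unless $c>n^{\e/2}$, so assume this inequality. Let $\psi\in\Irr(S_n)$ correspond to a diagram whose diagonal has length $d$. Every cell lies in one of the first $d$ rows or the first $d$ columns, and hook lengths within a row or column are distinct. So the diagram has at most $2d$ rim hooks of any given length, and the same holds for its subdiagrams. The Murnaghan--Nakayama rule gives $|\psi(g)|\le(2d)^c$. The diagram also contains a $d\times d$ square, so the hook formula gives
\[
\psi(1)\ge\frac{(d^2)!}{(2d)^{d^2}}\ge\Big(\frac d{2\mathrm e}\Big)^{d^2}.
\]
If $d^2\ge2c/\e$, then $d$ is large, and $\psi(1)^\e\ge(d/2\mathrm e)^{2c}\ge(2d)^c\ge|\psi(g)|$. Otherwise $|\psi(g)|^2\le(8c/\e)^c$. Hence $M(g)\le(8c/\e)^c$.

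Fix $\gamma$ with $\beta<\gamma<1/\ell$, and apply Proposition \ref{sym} with $R=\lfloor c^\gamma\rfloor$. For large $n$ and $c>n^{\e/2}$, the binomial coefficient there is at most $(n+1)^{R^\ell}\le\mathrm e^c$. Passing from $S_n$ to $Alt_n$ costs a factor of at most $2^\ell$. Thus $\PP(\cyc(w)=c)\le2^\ell(2\mathrm e\,c^{-\gamma})^c$, and
\[
\EE\,M(w)^\beta\le1+2^\ell\sum_{c>n^{\e/2}}\big(2\mathrm e\,(8/\e)^\beta c^{\beta-\gamma}\big)^c.
\]
The sum tends to $0$ as $n\to\infty$.
\end{proof}

For a conjugation-invariant probability distribution $u$ on $G$ and $\chi\in\Irr(G)$, put $\hat u(\chi)=\sum_gu(g)\chi(g)/\chi(1)$. These coefficients multiply under convolution. For $2\le r\le\infty$ and $1/r+1/r'=1$, we have the Hausdorff--Young inequality
\begin{equation}\label{HY}
\|u-U_G\|_r^{r'}\le\sum_{\chi\ne1}\chi(1)^2|\hat u(\chi)|^{r'}.
\end{equation}
It follows by interpolation between Parseval's identity at $r=2$ and the triangle inequality at $r=\infty$.

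Let $u_g$ be the uniform distribution on the $\hat G$-class of $g\in G$. If $\psi\in\Irr(\hat G)$ lies over $\chi$, then $\hat u_g(\chi)=\psi(g)/\psi(1)$ and $\psi(1)\ge\chi(1)$. So $|\hat u_g(\chi)|$ is at most both $1$ and $M(g)^{1/2}\chi(1)^{\e-1}$. Hence for $0\le t\le1$,
\begin{equation}\label{interp}
|\hat u_g(\chi)|\le M(g)^{t/2}\chi(1)^{-t(1-\e)}.
\end{equation}
Also $p_{w,G}$ is invariant under conjugation by $\hat G$, so it equals $\EE\,u_w$.

\begin{proof}[Proof of Theorem \ref{fourier}]
Choose $0<t<2/\ell$ and $\e$ so that $t(1-\e)>2/\ell-\eta/2$. By (\ref{interp}) and Lemma \ref{moment}, for large $n$ we have
\[
|\EE\,\chi(w)|\le2\chi(1)^{1-2/\ell+\eta/2}.
\]
The least degree of a non-trivial irreducible character tends to infinity with $n$, so the factor $2$ can be absorbed. For $\chi=1$ there is nothing to prove.
\end{proof}

\begin{proof}[Proof of Theorem \ref{waring}]
(i) Let $w=w_1\cdots w_N$. Since the words are disjoint, $p_{w,G}$ is the expectation of $u=u_{g_1}*\cdots*u_{g_N}$, where the $g_i$ are independent with distributions $p_{w_i,G}$. Let $2\le r\le\infty$ and $t_i\in(0,1]$, and put $s=r'(1-\e)\sum t_i-2$. By (\ref{HY}) and (\ref{interp}),
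\begin{equation}\label{conv}
\|u-U_G\|_r\le(\zeta_G(s)-1)^{1/r'}\prod_{i=1}^NM(g_i)^{t_i/2}.
\end{equation}

Suppose that $p\ge2$, and take $r=p$. As $p'\theta>1$, we can choose $t_i<2/\ell_i$ and $\e$ so that $s>0$. Take expectations in (\ref{conv}) and apply Lemma \ref{moment}. For large $n$ this gives
\[
\|p_{w,G}-U_G\|_p\le2^N(\zeta_G(s)-1)^{1/p'},
\]
and (c) finishes the proof.

Suppose that $1<p<2$. Take $r=2$, and put $\lambda=2(1-1/p)$. We have
\[
\sum_i\min\Big\{1,\frac2{\lambda\ell_i}\Big\}>1.
\]
Indeed, if some term equals $1$ this holds because $N\ge2$, and otherwise the sum is $2\theta/\lambda$. So we can choose $t_i<\min\{1,2/(\lambda\ell_i)\}$ and $\e$ with $s>0$. By H\"older's inequality,
\[
\|u-U_G\|_p\le\|u-U_G\|_1^{1-\lambda}\|u-U_G\|_2^\lambda\le2\|u-U_G\|_2^\lambda.
\]
Since $\lambda t_i/2<1/\ell_i$, (\ref{conv}) and Lemma \ref{moment} give $\|p_{w,G}-U_G\|_p\le2^{N+1}(\zeta_G(s)-1)^{\lambda/2}$ for large $n$. Again (c) applies.

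(ii) Fix $\ell\ge2$. For large $n$, choose $f$ with $\ell\le f<3\ell$ such that $a=(n-f)/\ell$ is an even integer. A permutation with $a$ cycles of length $\ell$ and $f$ fixed points is even and satisfies $x^\ell=1$. So by Stirling's formula,
\[
P_{Alt_n}(x^\ell)\ge\frac1{f!\,\ell^a\,a!}\ge c(\ell)\,n^{1/2}(n!)^{-1/\ell}
\]
for some $c(\ell)>0$. Hence, with $G=Alt_n$ and some $c>0$ independent of $n$,
\[
\|p_{w,G}\|_p\ge|G|^{1-1/p}\prod_iP_G(x^{\ell_i})\ge c\,n^{N/2}(n!)^{1-1/p-\theta}.
\]
This tends to infinity.
\end{proof}

\section{Proof of Theorem \ref{linear}}

Theorem \ref{prob} gives no information when $\ell$ is comparable with $n$ or larger. In that range we use the following lemma. Its proof is a leading-term argument of the kind used by Tomanov \cite{To} for words with constants.

\begin{lemma}\label{torus}
Let $\GG$ be one of the connected groups $SL_n$, $Sp_n$, $SO_n$ over an algebraically closed field $F$, with $n>18$, and put $a=\lfloor\frac{n-1}2\rfloor$. For $1\ne w\in F_k$, the variety $X=\{\rho\in\Hom(F_k,\GG):\rho(w)\hbox{ is scalar}\}$ has codimension at least $a$ in $\GG^k$.
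\end{lemma}

\begin{proof}
Choose a basis of the natural module containing vectors $v_{\pm1},\ldots,v_{\pm a}$. If there is a form, take these to be mutually perpendicular hyperbolic pairs, perpendicular to the remaining basis vectors. Let $T\le\GG$ be the $a$-dimensional torus of elements which multiply $v_{\pm i}$ by $h_i^{\pm1}$ and fix the remaining basis vectors. Call a non-empty set $J\subseteq\{\pm1,\ldots,\pm a\}$ \emph{admissible} if $J\cap(-J)=\emptyset$, and let $V_J=\langle v_j:j\in J\rangle$.

Fix a point $\rho$ on an irreducible component $X_0$ of $X$. For $b_1,\ldots,b_k\in\GG$ and $h\in T$, define $\rho_h(x_i)=\rho(x_i)b_ihb_i^{-1}$. With $\ell=|w|$ we have
\[
\rho_h(w)=y_0h^{\e_1}y_1h^{\e_2}\cdots y_{\ell-1}h^{\e_\ell}y_\ell,\qquad\e_j=\pm1,
\]
where the $y_j$ do not depend on $h$. For $0<j<\ell$ we have $y_j=b_i^{-1}yb_{i'}$ for some $i,i'$ and some $y$ independent of $b_1,\ldots,b_k$. As $w$ is reduced, $i=i'$ implies $\e_j=\e_{j+1}$.

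We claim that $b_1,\ldots,b_k$ can be chosen so that, for all $0<j<\ell$ and all admissible $J$, the submatrix of $y_j$ with rows $\e_jJ$ and columns $\e_{j+1}J$ is invertible. These are finitely many open conditions on the irreducible variety $\GG^k$, so it is enough to satisfy each one separately. If $i\ne i'$, then $y_j$ can be any element of $\GG$. Since $|J|<n/2$, some element maps $V_{\e_{j+1}J}$ onto $V_{\e_jJ}$. If $i=i'$, then $y_j$ can be any conjugate of $y$. Some conjugate stabilizes $V_{\e_jJ}$, because the stabilizer is parabolic. This proves the claim.

With this choice, $\{h\in T:\rho_h\in X\}$ is finite. Otherwise it contains a curve. A point at infinity of the curve gives $h\in T(F((z)))\setminus T(F[[z]])$ such that $\rho_h(w)$ is a scalar in $F$. Let $-m<0$ be the least valuation of a diagonal entry of $h$. It is attained on an admissible set $J$. Modulo $z$, the matrix $z^mh^{\pm1}$ is diagonal with support $\pm J$. By the claim, $z^{m\ell}\rho_h(w)$ is then non-zero modulo $z$, a contradiction.

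So the preimage of $X_0$ under the morphism $h\mapsto\rho_h$ is finite, and it contains $h=1$. Since $\GG^k$ is smooth, this preimage has dimension at least $a-\codim X_0$. The lemma follows.
\end{proof}

We now prove the theorem. Convolution with a probability distribution does not increase the $L^\infty$-distance from $U_G$, so extra factors do no harm. Alternating groups are covered by Theorem \ref{waring}. For groups of Lie type of bounded rank, there is a number of factors depending only on the rank which works for all non-trivial words; see \cite[Prop.~8.5]{Sh} and the discussion following \cite[Thm.~4]{LST}. So it remains to treat $G=Cl_n(q)$ with $n>18$.

Larsen and Tiep \cite{LT} proved that there is an absolute constant $c_0>0$ such that
\begin{equation}\label{LT}
|\chi(g)|\le\chi(1)^{1-c_0\log|g^G|/\log|G|}
\end{equation}
for all $g\in G$ and $\chi\in\Irr(G)$. Let $w\ne1$ have length at most $\ell$.

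Suppose that $n\ge240\ell$. By Theorem \ref{prob}, (d) and (\ref{order}), the probability that the value of $w$ lies in a class of size at most $|G|^{1/2}$ is at most $|G|^{60/n-1/(2\ell)}\le|G|^{-1/(4\ell)}$. So (\ref{LT}) gives
\[
\frac{|\EE\,\chi(w)|}{\chi(1)}\le\chi(1)^{-c_0/2}+|G|^{-1/(4\ell)}.
\]

Suppose that $n<240\ell$, so that $q\to\infty$ as $|G|\to\infty$. Apply Lemma \ref{torus} and the Lang--Weil upper bound \cite{LW} to the relevant $\F_q$-form of $\GG$. The number and degrees of the equations are bounded in terms of $\ell$, so $P_G(w)=O_\ell(q^{-a})$. For large $q$ this is at most $q^{-n/3}\le|G|^{-1/(3n)}$. Every proper subgroup of $G$ has index at least $q^{n/2}$ \cite[Sec.~5.2]{KL}, so every non-identity class has size at least $|G|^{1/(2n)}$. Hence (\ref{LT}) gives
\[
\frac{|\EE\,\chi(w)|}{\chi(1)}\le\chi(1)^{-c_0/(480\ell)}+|G|^{-1/(720\ell)}.
\]

In both cases, once $|G|$ is large, we have $|\EE\,\chi(w)|/\chi(1)\le2\chi(1)^{-c_1/\ell}$ with $c_1>0$ absolute. Now let $w$ be a product of $N=\lceil4\ell/c_1\rceil$ disjoint non-trivial words of length at most $\ell$. By (\ref{HY}),
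\[
\|p_{w,G}-U_G\|_\infty\le2^N(\zeta_G(2)-1).
\]
The right hand side tends to $0$ as $|G|\to\infty$, by \cite{LiS2}. This proves Theorem \ref{linear}.

\section{Proof of Corollaries \ref{rep} and \ref{growth}}

For Corollary \ref{rep}(i) and Corollary \ref{growth}, we may replace $\Gamma$ by the one-relator group $\langle x_1,\ldots,x_k\mid w\rangle$ which maps onto it. We may also take $w$ cyclically reduced of length $\ell$, since shortening $w$ improves both bounds.

Apply Proposition \ref{main} with $I=GL_n(q)$ and $g=1$. Here $e_t=n-t$ for $t\le n$, so
\[
|\Hom(\Gamma,GL_n(q))|\le q^{kn^2-(n-8\ell)^2/\ell}
\]
for every prime power $q$. The Lang--Weil estimate gives Corollary \ref{rep}(i) in positive characteristic. The representation scheme is of finite type over $\mathbb Z$, so its dimension in characteristic zero equals its dimension in all large characteristics. This proves (i).

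By \cite[Prop.~2.5]{LST}, a word which is almost uniform in $L^\infty$ on all finite simple groups of Lie type induces a flat morphism on every semisimple algebraic group. So (ii) follows from Theorem \ref{linear}.

Finally, each subgroup of index $n$ in $\Gamma$ is the stabilizer of the point $1$ in exactly $(n-1)!$ transitive actions on $\{1,\ldots,n\}$. Hence $a_n(\Gamma)\le n\,(n!)^{k-1}P_{S_n}(w)$, and Corollary \ref{growth} follows from Proposition \ref{sym}.

\end{document}
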